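\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={14.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\shT}{\mathcal{T}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\IC}{\mathrm{IC}}
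\newcommand{\ic}{\mathrm{ic}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Chern classes of perverse sheaves]{The Chern Classes of Perverse Sheaves on Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which homology classes of a flag variety $G/P$ are Chern--Schwartz--MacPherson classes of perverse sheaves, with no condition on the stratification. They are exactly the non-negative integer combinations of the classes of the intersection complexes of Schubert varieties. Each coefficient is the dimension of the only cohomology group of the tensor product with a general translate of a tilting sheaf. We deduce sharp bounds on Betti numbers, and a sign rule for the equivariant structure constants of Segre classes in the Kazhdan--Lusztig basis. We also prove a corrected and optimal form of the two-step positivity conjecture of Feh\'er and Rim\'anyi for degeneracy loci. As an example, we write out the inequalities for quadrics of dimension three and four.
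\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $G$ be a complex semisimple group of adjoint type, with opposite Borel subgroups $B$, $B^-$, maximal torus $T=B\cap B^-$, and a parabolic subgroup $P\supseteq B$. The flag variety $X=G/P$, of dimension $n$, is paved by the Schubert cells and by the opposite Schubert cells
\[
X_w^\circ=BwP/P,\qquad X^{w\circ}=B^-wP/P .
\]
Here $w$ runs over the set $W^P$ of minimal coset representatives in the Weyl group, and the two cells have dimension $\ell(w)$ and $n-\ell(w)$. We denote their closures by $X_w$ and $X^w$.

The basic positivity theorem of Schubert calculus says that the classes of effective cycles on $X$ are the non-negative combinations of the $[X_w]$. In this article we solve the same problem for total Chern classes, with perverse sheaves in place of effective cycles.

\subsubsection{Chern classes of constructible complexes}
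Fix a field $\kk$ of any characteristic. By a \emph{complex} on a variety $Y$ over $\CC$ we mean a bounded, algebraically constructible complex of sheaves of $\kk$-vector spaces. A complex $F$ defines the constructible function
\[
\chi_F(y)=\sum_i(-1)^i\dim H^i(F_y).
\]
Suppose $Y$ is smooth and projective, and identify its integral homology and cohomology. MacPherson \cite{Mac} attaches to a constructible function $\varphi$ its \emph{Chern class} $c(\varphi)\in H^*(Y)$. It is additive in $\varphi$, commutes with proper push-forward, and satisfies $c(\one_Y)=c(TY)$. The \emph{Segre class} is $s(\varphi)=c(\varphi)/c(TY)$. We write $c(F)$ and $s(F)$ for the classes of $\chi_F$. For instance, a smooth closed subvariety $Z$ of dimension $d$ gives the perverse sheaf $\kk_Z[d]$, whose Chern class is the push-forward of $(-1)^dc(TZ)$.

Two general sign rules are known on $X$. Aluffi, Mihalcea, Sch\"urmann and Su \cite{AMSS2} showed that the Schubert coefficients of $s(F)$ alternate in sign when $F$ is perverse. Sch\"urmann, Simpson and Wang \cite{SSW} showed that the Euler characteristic of a general intersection of two smooth affine subvarieties has the sign $(-1)^{\dim}$. It follows that the structure constants of the Segre classes of Schubert cells alternate in sign. Neither result says which classes occur as $c(F)$.

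\subsubsection{The two-step positivity conjecture}
The same question arises for degeneracy loci. An invariant subvariety $\Sigma$ of a representation of $\GL_k$ has an equivariant Segre class \cite{Ohm}. This is a symmetric power series whose lowest term is the Thom polynomial of $\Sigma$. Thom polynomials of singularities are Schur positive \cite{PW}, and one would like to know which series replace the Schur functions in higher degree.

Feh\'er and Rim\'anyi \cite[\S1.5]{FR} proposed the Segre classes $\tilde s_\lambda$ of matrix Schubert cells. They conjectured two properties:
\begin{enumerate}
\item Segre classes of geometrically relevant loci, such as quiver loci and singularity loci, are non-negative combinations of the $\tilde s_\lambda$.
\item The Schur expansion of each $\tilde s_\lambda$ alternates in sign.
\end{enumerate}
They proved (1) for the loci of matrices of given rank, and (2) follows from \cite{AMSS2}. For singularities, however, (1) cannot hold as stated. A calculation in one variable, Example~\ref{ex:A3}, shows that the signs are in general neither constant nor alternating. The problem is thus to find the correct statement.

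\subsection{Main results}
Let $\IC_w$ and $\IC^w$ be the intersection complexes of $X_w$ and $X^w$. Let $\shT^w$ be the indecomposable tilting sheaf for the opposite cells which is supported on $X^w$; it is built in Construction~\ref{con:tilting}. Our main result is Theorem~\ref{thm:flag}:

\begin{theorem}\label{thm:A}
Let $F$ be any perverse sheaf on $X$. For general $g\in G$, the cohomology $H^i(X,F\otimes g_*\shT^w)$ vanishes unless $i=-n$, and
\[
c(F)=\sum_{w\in W^P}m_w(F)\,c(\IC_w),\qquad m_w(F)=\dim H^{-n}(X,F\otimes g_*\shT^w).
\]
Hence the Chern classes of perverse sheaves on $X$ form the free commutative monoid on the classes $c(\IC_w)$.
\end{theorem}

If $F$ is constructible for the Schubert cells, the $m_w(F)$ are its Jordan--H\"older multiplicities. The point is that $F$ is arbitrary. The inequalities $m_w(F)\ge0$ are then a complete list of the linear inequalities among the Euler characteristics of general Schubert sections of $F$. In characteristic zero the same numbers bound the Betti numbers of these sections, see Theorem~\ref{thm:morse}.

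Next, let $\alpha_1,\dots,\alpha_r\in H^2_T(\mathrm{pt})$ be the equivariant first Chern classes of the simple root spaces of $B$, and set
\[
z_i=\frac{-\alpha_i}{1+\alpha_i}.
\]
We write $c^T$ and $s^T$ for the equivariant classes of \cite{Ohm}, in completed equivariant cohomology. The class $\sigma^w=(-1)^{n-\ell(w)}s^T(\IC^w)$ is $[X^w]$ plus terms of higher degree. In \S\ref{sec:equivariant} we prove:

\begin{theorem}\label{thm:B}
\begin{enumerate}
\item If $F$ is a $T$-equivariant perverse sheaf on $X$, then $c^T(F)$ is a combination of the $c^T(\IC_w)$ with coefficients in $\NN[[z_1,\dots,z_r]]$.
\item For $u,v\in W^P$ we have
\[
\sigma^u\sigma^v=\sum_w(-1)^{\ell(w)-\ell(u)-\ell(v)}\,m_{uv}^w\,\sigma^w,\qquad m^w_{uv}\in\NN[[z_1,\dots,z_r]].
\]
\end{enumerate}
\end{theorem}

Finally we return to degeneracy loci, with $\kk=\QQ$. For an irreducible variety $Z$ put
\[
\ic_Z=(-1)^{\dim Z}\chi_{\IC(Z)}.
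\]
This function equals $1$ wherever $Z$ is rationally smooth. Let $\hat s_\lambda$ be the stable Segre class of the function $\ic$ of the Grassmannian Schubert variety with class $s_\lambda$. Call a representation of $\GL_k$ \emph{polynomial} if it is a sum of Schur functors of $(\CC^k)^\vee$. Spaces of jets of maps $(\CC^k,0)\to(\CC^l,0)$ are polynomial, so the following applies to all singularity classes.

\begin{theorem}\label{thm:C}
Let $\Sigma$ be a closed irreducible invariant subvariety, of codimension $c$, in a polynomial representation of $\GL_k$.
\begin{enumerate}
\item There are integers $m_\lambda\ge0$ with
\[
s^{\GL_k}(\ic_\Sigma)=\sum_\lambda(-1)^{|\lambda|-c}\,m_\lambda\,\hat s_\lambda .
\]
The same holds for $s^{\GL_k}(\one_\Sigma)$ if $\Sigma$ is instead a locally closed invariant local complete intersection whose inclusion is an affine morphism.
\item There are integers $b_{\lambda\mu}\ge0$ with $\hat s_\lambda=\sum_\mu(-1)^{|\mu|-|\lambda|}b_{\lambda\mu}s_\mu$.
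\item Each $\hat s_\lambda$ equals $s^{\GL_k}(\ic_\Sigma)$ for some such $\Sigma$, of codimension $|\lambda|$.
\end{enumerate}
\end{theorem}

Part (2) is a case of \cite{AMSS2}, and the new statement is (1). By (3), no other choice of building blocks gives a stronger sign rule. We stress that Theorem~\ref{thm:C} replaces the conjecture of \cite{FR}. We do not determine which individual loci are positive in the original basis $\tilde s_\lambda$.

The proofs run as follows. A tilting sheaf is built from extensions by zero from affine cells, and so is its Verdier dual. Artin's theorem therefore bounds the cohomology of a transverse tensor product from both sides, which leaves a single degree. A local calculation shows that the resulting functionals are dual to the intersection complexes. We carry this out for any projective manifold with two transverse Bia\l ynicki-Birula decompositions, and then apply it to $X$, to approximations of its Borel construction, and to Grassmannians.

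\subsection{Related work}
The closest earlier work is \cite{SSW}, from which we take the method of combining Artin vanishing with Kleiman transversality. There both factors are supported on affine subvarieties. The use of $!$- and $*$-extensions in general position to isolate one degree goes back to Beilinson \cite{Bei}. Replacing an affine cell by a tilting sheaf is what lets us remove every hypothesis on $F$.

Tilting perverse sheaves are studied in \cite{BBM}, and Construction~\ref{con:tilting} is the minimal extension given there. A two-sided estimate like ours underlies Mirkovi\'c's observation that tilting sheaves are exact for convolution, see \cite{AB}. Proposition~\ref{prop:orth} is a form of geometric Ringel duality \cite{BBM,Yun}. We include a proof because we need it over any field and beyond flag varieties.

The classes $c(\IC_w)$ are the Kazhdan--Lusztig classes of \cite{AMSS1}. Their $K$-theoretic versions and the dual basis appear in \cite{LSZZ}. The sign rules of \cite{AMSS1,AMSS2} come from the effectivity of characteristic cycles. Theorem~\ref{thm:A} does not follow in this way, since it fails for general effective Lagrangian cycles, see \S\ref{sec:example}. The lowest degree terms of Theorems~\ref{thm:B} and~\ref{thm:C} recover the positivity theorems of Graham \cite{Gra} and of Pragacz and Weber \cite{PW}. The group action in \S\ref{sec:equivariant} is that of Anderson, Griffeth and Miller \cite{AGM}.

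\section{Opposite pavings and tilting sheaves}\label{sec:setup}
In this section we collect the facts on transversality that we need, and construct the tilting sheaves. All functors are derived, all stratifications are algebraic Whitney stratifications, and $\DD$ is Verdier duality. Throughout, $Y$ is a smooth connected projective variety of dimension $n$.

\subsection{Transversality}
Two stratifications are \emph{transverse} if their strata meet transversally. In that case the intersections of their strata again form a stratification. Two complexes are \emph{transverse} if they are constructible for transverse stratifications. We use three standard results.

\begin{itemize}
\item[(T1)] Let $i\colon S\to M$ be a locally closed embedding of smooth varieties, of codimension $c$, transverse to a stratification of $M$. On complexes constructible for this stratification, the natural map $i^*[-2c]\to i^!$ is an isomorphism, and $i^*[-c]$ preserves perverse sheaves \cite[5.4.13, 10.3.16]{KS}.
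\item[(T2)] If $S$ is affine and $A$ is perverse on $S$, then $H^i_c(S,A)=0$ for $i<0$. If $j$ is an affine locally closed embedding, then $j_!$ and $j_*$ preserve perverse sheaves \cite[\S4.1]{BBD}, \cite[Ch.~6]{SchBook}.
\item[(T3)] If $\varphi$ and $\psi$ are functions on $Y$, constructible for transverse stratifications, then $s(\varphi\psi)=s(\varphi)s(\psi)$ \cite[Thm.~1.2]{Sch}.
\end{itemize}

For complexes $F$ and $K$ on $Y$, set
\[
F\odot K=(F\otimes K)[-n],\qquad \langle F,K\rangle=R\Gamma(Y,F\odot K).
\]

\begin{lemma}\label{lem:product}
Suppose $F$ and $K$ are transverse.
\begin{enumerate}
\item If $F$ and $K$ are perverse, so is $F\odot K$.
\item $\DD(F\odot K)\cong\DD F\odot\DD K$. In particular $\langle F,K\rangle$ is dual to $\langle\DD F,\DD K\rangle$.
\item $\chi\langle F,K\rangle=(-1)^n\int_Ys(K)\,c(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal $\delta$ of $Y\times Y$ is transverse to the product stratification, and $F\odot K=\delta^*(F\boxtimes K)[-n]$. So (1) and (2) follow from (T1). By (T3) we have $c(F\otimes K)=s(K)c(F)$. Pushing forward to a point gives (3).
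\end{proof}

\subsection{Opposite pavings}
Let $\Gm$ act on $Y$ with a finite set $I$ of fixed points. For $p\in I$ put
\[
Y_p^+=\{y\mid\lim_{t\to0}t\cdot y=p\},\qquad Y_p^-=\{y\mid\lim_{t\to\infty}t\cdot y=p\}.
\]
By \cite{BB}, these cells are affine spaces on which $\Gm$ acts linearly. We write $d_p$ and $n-d_p$ for their dimensions, and $j_p\colon Y_p^+\to Y$ and $i_p\colon Y_p^-\to Y$ for their inclusions.

\begin{definition}\label{def:pavings}
The action defines \emph{opposite pavings} if the decompositions $\shS^+=\{Y_p^+\}$ and $\shS^-=\{Y_p^-\}$ are transverse Whitney stratifications.
\end{definition}

\begin{example}\label{ex:flag}
Let $\Gm$ act on $X=G/P$ through a regular dominant cocharacter. The cells are the $X_w^\circ$ and the $X^{w\circ}$. Each family consists of the finitely many orbits of an algebraic group, so it is a Whitney stratification. The two are transverse because $\mathfrak b+\mathfrak b^-=\mathfrak g$.
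\end{example}

We fix opposite pavings of $Y$ until the end of \S\ref{subsec:general}. By (T2), the complexes
\[
\Delta_p=j_{p!}\kk[d_p],\qquad\nabla_p=j_{p*}\kk[d_p]
\]
are perverse. The intersection complex $\IC_p$ of the closure of $Y_p^+$ is the image of $\Delta_p\to\nabla_p$. All three are $\shS^+$-constructible.

\subsection{Tilting sheaves}

\begin{definition}
An $\shS^-$-constructible complex $\shT$ is \emph{tilting} if, for every $p$, both $i_p^!\shT$ and $i_p^*\shT$ are constant sheaves placed in degree $d_p-n$. We write $\rho_p(\shT)$ for the rank of the natural map $i_p^!\shT\to i_p^*\shT$. The same terms apply on an open union of cells of $\shS^-$.
\end{definition}

A tilting complex is perverse, and its Verdier dual is tilting. Filtering $Y$ by closed unions of cells shows that it is an iterated extension of the objects $i_{p!}\kk[n-d_p]$, and also an iterated extension of the objects $i_{p*}\kk[n-d_p]$.

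\begin{construction}\label{con:tilting}
For $q\in I$ we construct a tilting complex $\shT^q$ with
\begin{equation}\label{eq:rho}
\rho_p(\shT^q)=\delta_{pq}\qquad\text{for all }p\in I.
\end{equation}
Order the cells of $\shS^-$ by decreasing dimension, so that each initial segment has open union. We take $\shT^q$ to be zero on the cells preceding $Y_q^-$, and $\kk[n-d_q]$ on $Y_q^-$. We then extend over one cell at a time.

Suppose $\shT$ is already defined on an initial segment $U'$, and let $U=U'\cup Y_p^-$ be the next one. Write $u\colon U'\to U$ and $i\colon Y_p^-\to U$ for the open and closed inclusions. By the two filtrations of $\shT$ and (T2), both $u_!\shT$ and $u_*\shT$ are perverse. The cone $i_*i^*u_*\shT$ of the map between them therefore lies in perverse degrees $-1$ and $0$. Hence
\[
i^!u_!\shT\cong i^*u_*\shT[-1]
\]
lies in perverse degrees $0$ and $1$. Its cohomology sheaves are locally constant and $Y_p^-$ is contractible. So it splits as $A\oplus A'[-1]$, where $A$ and $A'$ are constant sheaves placed in degree $d_p-n$. Define $\shT'$ by the triangle
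\[
i_*A'[-1]\longrightarrow u_!\shT\longrightarrow\shT',
\]
whose first arrow is adjoint to the inclusion of the summand.

Then $u^*\shT'=\shT$, $i^*\shT'\cong A'$ and $i^!\shT'\cong A$, so $\shT'$ is tilting. The last isomorphism is the composite $A\to i^!u_!\shT\to i^!\shT'$. By naturality, its composite with $i^!\shT'\to i^*\shT'$ factors through $i^*u_!\shT=0$. Thus $\rho_p(\shT')=0$, as required.
\end{construction}

\begin{remark}\label{rem:indecomposable}
By construction, $\shT^q$ is supported on the closure of $Y_q^-$. It is also indecomposable. Indeed, a non-zero summand is tilting and has $\rho_p>0$ on any cell which is open in its support, whereas $\sum_p\rho_p(\shT^q)=1$.
\end{remark}

\section{Vanishing and orthogonality}\label{sec:vanishing}
This section contains the two statements on which everything else rests. We say that a complex is \emph{transverse to $\shS^-$} if it is constructible for some stratification transverse to $\shS^-$.

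\subsection{The vanishing theorem}

\begin{proposition}\label{prop:vanishing}
Let $F$ be a perverse sheaf on $Y$ transverse to $\shS^-$, and let $\shT$ be tilting. Then $H^i\langle F,\shT\rangle=0$ for $i\ne0$.
\end{proposition}

\begin{proof}
The projection formula gives
\[
\langle F,i_{p!}\kk[n-d_p]\rangle=R\Gamma_c\big(Y_p^-,\,i_p^*F[-d_p]\big).
\]
The cell $Y_p^-$ has codimension $d_p$, so $i_p^*F[-d_p]$ is perverse by (T1). The cell is affine, so the right-hand side has no cohomology in negative degrees by (T2). Since $\shT$ is an iterated extension of the $i_{p!}\kk[n-d_p]$, we get $H^i\langle F,\shT\rangle=0$ for $i<0$.

The pair $(\DD F,\DD\shT)$ satisfies the same hypotheses. By Lemma~\ref{lem:product}(2), the group $H^i\langle F,\shT\rangle$ is dual to $H^{-i}\langle\DD F,\DD\shT\rangle$, which vanishes for $i>0$.
\end{proof}

\subsection{Pairing with the intersection complexes}

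\begin{lemma}\label{lem:local}
Let $K$ be an $\shS^-$-constructible complex. The map $\langle\Delta_p,K\rangle\to\langle\nabla_p,K\rangle$ is isomorphic to the stalk at $p$ of the natural map $i_p^!K\to i_p^*K$, shifted by $[d_p-n]$.
\end{lemma}

\begin{proof}
Write $j=j_p$ and $A=j^*K[d_p-n]$, and let $e$ be the inclusion of $p$ in $Y_p^+$.

{\bf Step I. Restriction to $Y_p^+$.}
The projection formula gives $\Delta_p\odot K=j_!A$. By Lemma~\ref{lem:product}(2), the complex $\nabla_p\odot K$ is dual to $\Delta_p\odot\DD K$. So it lies in the essential image of $j_*$, and therefore equals $j_*A$. The map $\Delta_p\odot K\to\nabla_p\odot K$ is the identity over $Y_p^+$, hence is the natural map $j_!A\to j_*A$. We must therefore study
\[
R\Gamma_c(Y_p^+,A)\longrightarrow R\Gamma(Y_p^+,A).
\]

{\bf Step II. Contraction to $p$.}
The group $\Gm$ contracts $Y_p^+$ to $p$, and the cohomology sheaves of $A$ are locally constant on its orbits. By the contraction principle \cite[3.7.5]{KS}, the maps $e^!A\to R\Gamma_c(Y_p^+,A)$ and $R\Gamma(Y_p^+,A)\to e^*A$ are isomorphisms. So our map is the natural map $e^!A\to e^*A$.

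{\bf Step III. Comparison with $Y_p^-$.}
Let $U$ be the union of the cells of $\shS^-$ whose closure contains $Y_p^-$. It is open and $\Gm$-stable and contains $p$, so it contains $Y_p^+$. We work on $U$, where $i=i_p$ is a closed embedding. The set $Y_p^+\cap Y_p^-$ is $\Gm$-stable, and finite by transversality, so it is $\{p\}$. Consider
\begin{equation}\label{eq:two maps}
i_*i^!K\longrightarrow K\longrightarrow i_*i^*K.
\end{equation}
All three terms are $\shS^-$-constructible, so on them $j^*$ and $j^!$ agree naturally up to shift, by (T1). Apply base change for $j^!$ to the first arrow and base change for $j^*$ to the second. This shows that $j^*[d_p-n]$ turns \eqref{eq:two maps} into $e_*e^!A\to A\to e_*e^*A$. Taking stalks at $p$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:orth}
For $p,q\in I$ we have $\dim H^0\langle\IC_p,\shT^q\rangle=\delta_{pq}$.
\end{proposition}

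\begin{proof}
By Proposition~\ref{prop:vanishing}, the functor $H^0\langle-,\shT^q\rangle$ is exact on $\shS^+$-constructible perverse sheaves. So $H^0\langle\IC_p,\shT^q\rangle$ is the image of
\[
H^0\langle\Delta_p,\shT^q\rangle\longrightarrow H^0\langle\nabla_p,\shT^q\rangle.
\]
By Lemma~\ref{lem:local} this map has rank $\rho_p(\shT^q)$, and we conclude by \eqref{eq:rho}.
\end{proof}

\begin{remark}
Lemma~\ref{lem:local} also gives a converse to Proposition~\ref{prop:vanishing}. If $K$ is $\shS^-$-constructible and $\langle F,K\rangle$ lies in degree zero for $F=\Delta_p$ and $F=\nabla_p$, for all $p$, then $K$ is tilting.
\end{remark}

\section{The main theorem}\label{sec:main}
We now prove positivity for opposite pavings, and then specialize to flag varieties.

\subsection{Positivity for opposite pavings}\label{subsec:general}

\begin{theorem}\label{thm:general}
Let $F$ be a perverse sheaf on $Y$ transverse to $\shS^-$. Then
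\[
c(F)=\sum_{q\in I}m_q(F)\,c(\IC_q),\qquad m_q(F)=\dim H^0\langle F,\shT^q\rangle.
\]
\end{theorem}

\begin{proof}
The closures of the cells $Y_p^+$ give a basis of $H^*(Y)$. Up to sign, $c(\IC_p)$ is the class of such a closure plus classes of smaller dimension. So the $c(\IC_p)$ also form a basis. Consider the linear forms
\[
\mu_q(\gamma)=(-1)^n\int_Ys(\shT^q)\,\gamma .
\]
By Lemma~\ref{lem:product}(3) and Proposition~\ref{prop:vanishing}, we have $\mu_q(c(F))=m_q(F)$. This applies to $F=\IC_p$, so by Proposition~\ref{prop:orth} the $\mu_q$ form the basis dual to the $c(\IC_p)$.
\end{proof}

The same coefficients control Betti numbers. Set
\[
b(F,K)=\sum_i\dim H^i\langle F,K\rangle\,t^i .
\]

\begin{theorem}\label{thm:morse}
Suppose $\kk$ has characteristic zero. Let $F$ be as in Theorem~\ref{thm:general}, and let $K$ be any $\shS^-$-constructible complex. Then
\[
\sum_qm_q(F)\,b(\IC_q,K)-b(F,K)\in(1+t)\,\NN[t,t^{-1}].
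\]
In particular $\dim H^i(Y,F)\le\sum_qm_q(F)\dim H^i(Y,\IC_q)$ for all $i$.
\end{theorem}

\begin{proof}
We use two facts from \cite[\S1]{BBM} on stratifications by affine spaces. The indecomposable tilting sheaves are classified by their supports, which are the closures of the strata. Also, every complex constructible for the stratification is represented by a bounded complex of tilting sheaves.

By Remark~\ref{rem:indecomposable}, we may thus represent $K$ by a complex $C^\bullet$ with $C^i=\bigoplus_q(\shT^q)^{\oplus a_{iq}}$. After removing contractible summands, no component $\shT^q\to\shT^q$ of the differential is invertible. These components are then nilpotent.

By Proposition~\ref{prop:vanishing}, the spectral sequence of $C^\bullet$ has a single row. So $H^*\langle F,K\rangle$ is the cohomology of the complex $H^0\langle F,C^\bullet\rangle$, whose term in degree $i$ has dimension $\sum_qa_{iq}m_q(F)$. For $F=\IC_q$ the differential is zero, since a nilpotent endomorphism acts by zero on the line $H^0\langle\IC_q,\shT^q\rangle$. Hence $b(\IC_q,K)=\sum_ia_{iq}t^i$. For general $F$, the difference in the statement is therefore $1+t$ times the generating function of the ranks of the differentials. The last assertion is the case $K=\kk_Y[n]$.
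\end{proof}

Equality holds when $F$ is a sum of the $\IC_q$. So these are the best possible upper bounds in terms of $c(F)$.

\subsection{Flag varieties}

\begin{theorem}\label{thm:flag}
Let $F$ be a perverse sheaf on $X=G/P$, and let $g\in G$ be general. Then $\langle F,g_*\shT^w\rangle$ lies in degree zero. Its dimension $m_w(F)$ is the coefficient of $c(\IC_w)$ in $c(F)$. Moreover, the Euler characteristics $e_u(F)=\chi R\Gamma_c(gX^{u\circ},F)$ satisfy
\begin{equation}\label{eq:euler}
e_u(F)=\sum_{w\ge u}m_w(F)\,\chi_{\IC_w}(uP).
\end{equation}
\end{theorem}

\begin{proof}
Use the pavings of Example~\ref{ex:flag}. By Kleiman's theorem \cite{Kle}, the sheaf $g^*F$ is transverse to $\shS^-$. We have $\langle F,g_*\shT^w\rangle=\langle g^*F,\shT^w\rangle$, and $c(g^*F)=c(F)$ because $G$ is connected. So the first two claims follow from Proposition~\ref{prop:vanishing} and Theorem~\ref{thm:general}.

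By (T3), $e_u(F)=\int_Xs(\one_{X^{u\circ}})\,c(F)$. It is therefore enough to check \eqref{eq:euler} for $F=\IC_w$, where we may take $g=1$. The function $\chi_{\IC_w}$ is $\Gm$-invariant, so its Euler integral over $X^{u\circ}$ is its value at the only fixed point.
\end{proof}

This proves Theorem~\ref{thm:A}, since every non-negative combination of the $c(\IC_w)$ is the class of a direct sum. In characteristic zero, $\chi_{\IC_w}(uP)$ is $(-1)^{\ell(w)}$ times the value at $1$ of a parabolic Kazhdan--Lusztig polynomial. One then finds the $m_w(F)$ from \eqref{eq:euler} by inverting the Kazhdan--Lusztig matrix.

For Grassmannians the inequalities are already sharp on smooth varieties.

\begin{corollary}
Let $f\colon Z\to X$ be a morphism from a smooth projective variety of dimension $d$ which is semismall onto its image, for example a finite morphism. Then $(-1)^df_*c(TZ)$ is a non-negative integer combination of the $c(\IC_w)$, taken with $\kk=\QQ$. If $X$ is a Grassmannian, every $c(\IC_w)$ is of this form.
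\end{corollary}

\begin{proof}
The complex $f_*\QQ_Z[d]$ is perverse, and its Chern class is $(-1)^df_*c(TZ)$. For the last claim, take for $f$ a small resolution of $X_w$, which exists by \cite{Zel}.
\end{proof}

\section{Equivariant positivity}\label{sec:equivariant}
In this section we prove Theorem~\ref{thm:B}, by applying Theorem~\ref{thm:general} to approximations of the Borel construction of $X$.

\subsection{The mixing space}
The simple roots form a basis of the character lattice of $T$. Fix $m\ge1$, and put $\PP=(\PP^m)^r$ and $E=(\CC^{m+1}\setminus\{0\})^r$. We view $E$ as a $T$-torsor over $\PP$ in such a way that the $i$-th simple root space induces the bundle $\mathcal O(1)$ on the $i$-th factor. Let
\[
Y=E\times^TX,\qquad N=\dim Y=n+rm .
\]
Then $H^*(Y)=H^*_T(X)/(\alpha_1^{m+1},\dots,\alpha_r^{m+1})$, and the inverse limit of these rings is the completed equivariant cohomology of $X$.

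A $T$-equivariant perverse sheaf $F$ on $X$ descends to a complex on $Y$. We denote its shift by $[rm]$, which is perverse, by $F_Y$. By the definition of equivariant classes \cite{Ohm},
\begin{equation}\label{eq:descent}
s(F_Y)=(-1)^{rm}s^T(F)\quad\text{in }H^*(Y).
\end{equation}

\begin{lemma}\label{lem:mixing}
The variety $Y$ has opposite pavings indexed by pairs $(J,w)$, with $J\in\{0,\dots,m\}^r$ and $w\in W^P$, with the following properties.
\begin{enumerate}
\item The intersection complexes of the closures of the cells of $\shS^+$ have the Segre classes $(-1)^{rm}z^Js^T(\IC_w)$. Those for $\shS^-$ have the Segre classes $(-1)^{rm}z^Js^T(\IC^w)$.
\item A connected algebraic group $\Gamma$ acts on $Y$ so that, for any stratification $\shS$ of $Y$ and general $\gamma\in\Gamma$, the stratification $\gamma\shS^-$ is transverse to $\shS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gm$ act on each $\CC^{m+1}$ with weights $0,1,\dots,m$, and on $X$ through a cocharacter $\eta$ of $T$. Over the standard chart $\mathbb A$ around a coordinate point of $\PP$ we have $Y\cong\mathbb A\times X$. There $\Gm$ acts linearly on $\mathbb A$, and on $X$ through $\eta+\nu$, where $\nu$ depends only on the chart. Choose $\eta$ so that every $\eta+\nu$ is regular dominant.

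The cells of $\shS^+$ are then the restrictions of the bundles $E\times^TX_w^\circ$ to the attracting cells of $\PP$. The cells of $\shS^-$ are the restrictions of the bundles $E\times^TX^{w\circ}$ to the repelling cells of $\PP$. In every chart the two decompositions are products, so they are transverse Whitney stratifications.

The closures of the cells of $\PP$, of either kind, are products $L$ of linear subspaces, one for each multi-codimension $J=(j_1,\dots,j_r)$. We have
\[
s(\kk_L[\dim L])=(-1)^{rm-|J|}\prod_i\Big(\frac{\alpha_i}{1+\alpha_i}\Big)^{j_i}=(-1)^{rm}z^J.
\]
Locally, the intersection complex of a cell closure in $Y$ is the external product of $\kk_L[\dim L]$ with $\IC_w$ or $\IC^w$. So (1) follows from (T3).

For (2) we follow \cite{AGM}. Let $U$ be the unipotent radical of $B$, and let $\Gamma_0$ be the group of global sections of the group scheme $E\times^TU$ over $\PP$. As a variety, $\Gamma_0$ is the product of the spaces of sections of the line bundles induced by the positive root spaces. These bundles are globally generated, so $\Gamma_0$ surjects onto every fibre of the group scheme. Hence the orbits of
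\[
\Gamma=\Gamma_0\rtimes(\GL_{m+1})^r
\]
on $Y$ are the bundles $E\times^TX_w^\circ$. Every cell $S$ of $\shS^-$ is transverse to these orbits, so the action map $\Gamma\times S\to Y$ is a submersion. By generic smoothness, a general translate of $S$ is transverse to any given smooth subvariety of $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
The classes $s^T(\IC_w)$ form a basis of the completed equivariant cohomology over $\ZZ[[\alpha_1,\dots,\alpha_r]]=\ZZ[[z_1,\dots,z_r]]$, since they reduce to a basis of $H^*(X)$. The same is true of the $\sigma^w$. So the coefficients in the theorem are well-defined power series in the $z_i$. It is enough to prove that their reductions modulo $(z_1^{m+1},\dots,z_r^{m+1})$ have non-negative coefficients, for every $m$.

For (1), Lemma~\ref{lem:mixing}(2) shows that $\gamma^*F_Y$ is transverse to $\shS^-$ for general $\gamma$. It has the same Segre class as $F_Y$, since $\Gamma$ is connected. Theorem~\ref{thm:general}, Lemma~\ref{lem:mixing}(1) and \eqref{eq:descent} now give
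\[
s^T(F)=\sum_{J,w}m_{J,w}\,z^Js^T(\IC_w)\quad\text{in }H^*(Y),\qquad m_{J,w}\in\NN .
\]
Multiplying by $c^T(TX)$ gives the claim.

For (2), choose $\gamma$ so that $\gamma\shS^-$ is transverse to the common refinement of $\shS^+$ and $\shS^-$. At every point, the conormal spaces of the three strata through it are then linearly independent. Hence $\shS^-$ and $\gamma\shS^-$ are transverse, and their common refinement is transverse to $\shS^+$. By Lemma~\ref{lem:product}(1),
\[
F=(\IC^u)_Y\otimes\gamma_*(\IC^v)_Y[-N]
\]
is a perverse sheaf transverse to $\shS^+$. By (T3), its Segre class is $(-1)^{N+\ell(u)+\ell(v)}\sigma^u\sigma^v$.

Now apply Theorem~\ref{thm:general} to the inverse action of $\Gm$, which exchanges the two pavings. It expresses $s(F)$ as a non-negative integer combination of the classes
\[
(-1)^{rm}z^Js^T(\IC^w)=(-1)^{N+\ell(w)}z^J\sigma^w .
\]
This is the assertion of (2).\qed

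\section{Two-step positivity for degeneracy loci}\label{sec:loci}
In this section $\kk=\QQ$ and we fix $k\ge1$. All partitions have at most $k$ parts.

\subsection{The building blocks}
Let $S$ be the tautological subbundle on $\Gr(k,N)$. The ring
\[
\widehat\Lambda=\varprojlim_NH^*(\Gr(k,N))
\]
is the completion of $H^*(B\GL_k)$. It consists of the symmetric power series in the Chern roots of $S^\vee$.

For $\lambda_1\le N-k$, let $\Omega_\lambda^\circ\subset\Gr(k,N)$ be the Schubert cell on which the rank of the projection $S\to\CC^j$ to the first $j$ coordinates jumps exactly at $j=a+\lambda_{k+1-a}$, for $1\le a\le k$. Its closure $\Omega_\lambda$ has class $s_\lambda$.

The open subset of $\Gr(k,N+1)$ on which $S\to\CC^N$ is injective is a vector bundle over $\Gr(k,N)$. Its Schubert cells are the preimages of the Schubert cells of the base. So the classes
\[
\tilde s_\lambda=s(\one_{\Omega_\lambda^\circ}),\qquad\hat s_\lambda=s(\ic_{\Omega_\lambda})
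\]
are compatible as $N$ varies, if we set them to zero for $\lambda_1>N-k$. They define elements of $\widehat\Lambda$. The first are the functions of \cite{FR}, in $k$ variables. Both are $s_\lambda$ plus terms of higher degree, so both families are topological bases.

Let $V$ be a representation of $\GL_k$, and let $\shV$ be the bundle on $\Gr(k,N)$ associated with $V$ and the frame bundle of $S$. Let $\varphi$ be a function on $V$ which is constructible for an invariant stratification. Both the function and the stratification induce ones on $\shV$. We use Ohmoto's formula, as stated in \cite[\S2.2]{FR}: if a section $\tau$ of $\shV$ is transverse to the strata, then
\begin{equation}\label{eq:ohmoto}
s(\tau^*\varphi)=s^{\GL_k}(\varphi)\quad\text{in }H^*(\Gr(k,N)).
\end{equation}

\begin{example}\label{ex:A3}
Take $k=1$, and put $x=c_1(S^\vee)$ and $y=x/(1+x)$. Then
\[
\hat s_j=y^j,\qquad\tilde s_j=y^j-y^{j+1}.
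\]
In the space of jets of maps $(\CC,0)\to(\CC,0)$, the closure $\overline A_d$ of the singularity class $A_d$ is the linear subspace on which the first $d$ derivatives vanish. Its Segre class is
\[
\prod_{j=1}^d\frac{jx}{1+jx}=\prod_{j=1}^d\frac{jy}{1+(j-1)y}.
\]
For $d=1$ and $d=3$ this gives
\begin{align*}
s^{\GL_1}(\one_{\overline A_1})&=\hat s_1=\tilde s_1+\tilde s_2+\tilde s_3+\cdots,\\
s^{\GL_1}(\one_{\overline A_3})&=6\hat s_3-18\hat s_4+42\hat s_5-\cdots=6\tilde s_3-12\tilde s_4+30\tilde s_5-\cdots.
\end{align*}
In the basis $\tilde s_j$, the second class is not positive and the first does not alternate. In the basis $\hat s_j$, both obey the rule of Theorem~\ref{thm:C}.
\end{example}

\subsection{Proof of Theorem \ref{thm:C}}
Let $V$ be a polynomial representation, and let $F$ be any $\GL_k$-equivariant perverse sheaf on $V$. We claim that
\begin{equation}\label{eq:loci}
(-1)^{\dim V}s^{\GL_k}(F)=\sum_\lambda(-1)^{|\lambda|}m_\lambda\,\hat s_\lambda,\qquad m_\lambda\in\NN .
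\end{equation}
Fix $N$ and put $n=\dim\Gr(k,N)$. The sheaf $F$ induces a complex $F_\shV$ on $\shV$ such that $F_\shV[n]$ is perverse. Since $V$ is polynomial, $\shV$ is globally generated. So a general section $\tau$ is transverse to the strata, and by (T1) the complex
\[
F'=\tau^*F_\shV[n-\dim V]
\]
is perverse on $\Gr(k,N)$. By \eqref{eq:ohmoto}, its Segre class is $(-1)^{n-\dim V}s^{\GL_k}(F)$. By Theorem~\ref{thm:flag}, this class is a non-negative integer combination of the classes $s(\IC(\Omega_\lambda))=(-1)^{n-|\lambda|}\hat s_\lambda$. This proves $m_\lambda\in\NN$ for $\lambda_1\le N-k$. Since $N$ is arbitrary, \eqref{eq:loci} follows.

For the first assertion of (1), take $F=\IC(\Sigma)$. For the second, let $j$ be the inclusion of $\Sigma$. The shifted constant sheaf on a local complete intersection is perverse \cite[Ch.~6]{SchBook}, so $F=j_!\QQ[\dim\Sigma]$ is perverse by (T2).

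Part (2) follows from the main theorem of \cite{AMSS2}. It says that if $F$ is a perverse sheaf on a smooth variety with globally generated tangent bundle, then $(-1)^j$ times the $j$-dimensional component of $s(F)$ is effective. We apply it to $\IC(\Omega_\lambda)$ on each $\Gr(k,N)$.

For (3), put $N_0=k+\lambda_1$ and $V=\Hom(\CC^k,\CC^{N_0})$. Let $\Sigma$ be the closure of the set of injective maps with image in $\Omega_\lambda^\circ$. For $N\ge N_0$, the projection $S\to\CC^{N_0}$ is a section $\tau$ of $\shV$. The frame bundle of $S$ is open in $V\times\Hom(\CC^k,\CC^{N-N_0})$, and $\tau$ corresponds to the projection to $V$, which is smooth. So $\tau$ is transverse to every invariant stratification, and $\tau^*\ic_\Sigma=\ic_{\Omega_\lambda}$. By \eqref{eq:ohmoto}, we conclude that $s^{\GL_k}(\ic_\Sigma)=\hat s_\lambda$.\qed

\begin{remark}
The same proof works for a product of general linear groups, using a product of Grassmannians and products of the $\hat s_\lambda$. After dualizing the spaces at the sinks, this covers the representation spaces of all quivers in which each vertex is a source or a sink.
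\end{remark}

\section{Example: Quadrics of dimension three and four}\label{sec:example}
We first recall what Theorem~\ref{thm:flag} says on projective space. Let $Z\subset\PP^n$ be smooth of dimension $d$, and let $\chi_j$ be the Euler characteristic of a general linear section of codimension $j$. All Schubert varieties are smooth, so \eqref{eq:euler} gives
\[
m_j(\kk_Z[d])=(-1)^{d-j}(\chi_j-2\chi_{j+1}+\chi_{j+2}).
\]
This is the classical count of the singular members of a Lefschetz pencil on the linear section. New terms appear once a Schubert variety is singular.

\subsection{The Grassmannian $\Gr(2,4)$}
Take $\kk=\QQ$, and label the Schubert varieties by their dimensions, as $X_0,X_1,X_2,X_{2'},X_3,X_4$. Only $X_3$ is singular. It has a node at $X_0$, where $\chi_{\IC_3}=-2$. Inverting \eqref{eq:euler} gives
\begin{align*}
m_4&=e_4, & m_3&=e_4-e_3,\\
m_2&=e_2-e_3, & m_{2'}&=e_{2'}-e_3,\\
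m_1&=-e_1+e_2+e_{2'}-e_3, & m_0&=e_0-e_1-e_3+e_4 .
\end{align*}
Six integers $e_u$ come from a perverse sheaf if and only if these six expressions are non-negative.

For $F=\QQ_Z[3]$, with $Z$ a smooth section by a hypersurface of degree $d$, the adjunction formula gives $e_4=0$, $e_3=-d$, and
\[
e_2=e_{2'}=d^2-2d,\qquad e_1=-2d^3+4d^2-3d,\qquad e_0=2d^4-6d^3+8d^2-4d .
\]
Hence $m_4=0$, $m_3=d$, and
\[
m_2=m_{2'}=d(d-1),\qquad m_1=2d^2(d-1),\qquad m_0=2d^2(d^2-2d+2).
\]
For $d=1$ we get $c(F)=c(\IC_3)+2c(\IC_0)$. With $K=\QQ_X[4]$, the difference in Theorem~\ref{thm:morse} is then $t^{-1}+2+t=(1+t)(1+t^{-1})$.

\subsection{The quadric threefold}
Here the Schubert varieties are a point $X_0$, a line $X_1$, a quadric cone $X_2$ with vertex $X_0$, and $X_3=X$. The link of the vertex is $\mathbb{RP}^3$. So the value of $\chi_{\IC_2}$ at $X_0$ is $1$ if $\operatorname{char}\kk\ne2$, and $0$ if $\operatorname{char}\kk=2$. Accordingly,
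\[
m_0=\begin{cases}e_0-e_1&\text{if }\operatorname{char}\kk\ne2,\\ e_0-e_1+e_2-e_3&\text{if }\operatorname{char}\kk=2.\end{cases}
\]

Consider the function $\varphi=\one_{X_2}-\one_{X_0}$, for which $e_0=0$ and $e_1=1$. It is the local Euler obstruction of $X_2$, so its characteristic cycle is effective. It is also the function of a perverse sheaf in characteristic two. However, it violates the inequality $e_0\ge e_1$. Thus in any other characteristic, no positive multiple of $c(\varphi)$ is the Chern class of a perverse sheaf, whatever its stratification. The monoid of Theorem~\ref{thm:A} therefore depends on the coefficient field, and cannot be recovered from the effectivity of characteristic cycles.

\begin{thebibliography}{AMSS23}

\bibitem[AGM11]{AGM} D.~Anderson, S.~Griffeth and E.~Miller, \emph{Positivity and Kleiman transversality in equivariant $K$-theory of homogeneous spaces}, J. Eur. Math. Soc. \textbf{13} (2011), 57--84.

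\bibitem[AMSS22]{AMSS2} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann and C.~Su, \emph{Positivity of Segre--MacPherson classes}, Facets of Algebraic Geometry, Vol.~I, London Math. Soc. Lecture Note Ser. 472 (2022), 1--28.

\bibitem[AMSS23]{AMSS1} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann and C.~Su, \emph{Shadows of characteristic cycles, Verma modules, and positivity of Chern--Schwartz--MacPherson classes of Schubert cells}, Duke Math. J. \textbf{172} (2023); arXiv:1709.08697.

\bibitem[AB09]{AB} S.~Arkhipov and R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. \textbf{170} (2009), 135--183.

\bibitem[Bei87]{Bei} A.~Beilinson, \emph{On the derived category of perverse sheaves}, $K$-theory, Arithmetic and Geometry, Lecture Notes in Math. 1289 (1987), 27--41.

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

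\bibitem[BBM04]{BBM} A.~Beilinson, R.~Bezrukavnikov and I.~Mirkovi\'c, \emph{Tilting exercises}, Mosc. Math. J. \textbf{4} (2004), 547--557.

\bibitem[BB73]{BB} A.~Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973), 480--497.

\bibitem[FR18]{FR} L.~Feh\'er and R.~Rim\'anyi, \emph{Chern--Schwartz--MacPherson classes of degeneracy loci}, Geom. Topol. \textbf{22} (2018), 3575--3622.

\bibitem[Gra01]{Gra} W.~Graham, \emph{Positivity in equivariant Schubert calculus}, Duke Math. J. \textbf{109} (2001), 599--614.

\bibitem[KS90]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[Kle74]{Kle} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[LSZZ]{LSZZ} C.~Lenart, C.~Su, K.~Zainoulline and C.~Zhong, \emph{Geometric properties of the Kazhdan--Lusztig Schubert basis}, arXiv:2009.06595.

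\bibitem[Mac74]{Mac} R.~MacPherson, \emph{Chern classes for singular algebraic varieties}, Ann. of Math. \textbf{100} (1974), 423--432.

\bibitem[Ohm06]{Ohm} T.~Ohmoto, \emph{Equivariant Chern classes of singular algebraic varieties with group actions}, Math. Proc. Cambridge Philos. Soc. \textbf{140} (2006), 115--134.

\bibitem[PW07]{PW} P.~Pragacz and A.~Weber, \emph{Positivity of Schur function expansions of Thom polynomials}, Fund. Math. \textbf{195} (2007), 85--95.

\bibitem[Sch03]{SchBook} J.~Sch\"urmann, \emph{Topology of Singular Spaces and Constructible Sheaves}, Monografie Matematyczne 63, Birkh\"auser, 2003.

\bibitem[Sch17]{Sch} J.~Sch\"urmann, \emph{Chern classes and transversality for singular spaces}, Singularities in Geometry, Topology, Foliations and Dynamics, Birkh\"auser, 2017, 207--231.

\bibitem[SSW]{SSW} J.~Sch\"urmann, C.~Simpson and B.~Wang, \emph{A new generic vanishing theorem on homogeneous varieties and the positivity conjecture for triple intersections of Schubert cells}, arXiv:2303.13833.

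\bibitem[Yun09]{Yun} Z.~Yun, \emph{Weights of mixed tilting sheaves and geometric Ringel duality}, Selecta Math. \textbf{14} (2009), 299--320.

\bibitem[Zel83]{Zel} A.~Zelevinsky, \emph{Small resolutions of singularities of Schubert varieties}, Funct. Anal. Appl. \textbf{17} (1983), 142--144.

\end{thebibliography}

\end{document}
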